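\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\IN}{\mathbb N}
\newcommand{\IR}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathbf i}
\newcommand{\hd}{\operatorname{hd}}
\newcommand{\tl}{\operatorname{tl}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\title{Weighted remetrization and the fixed point property of $c_0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we construct an equivalent norm on $c_0$ for which every nonexpansive self-map of a non-empty closed bounded convex set has a fixed point. This solves the renorming problem for $c_0$. The norm is obtained by applying twice a remetrization formula with increasing weights, and it can be made arbitrarily close to the usual norm.
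\end{abstract}
\maketitle

\section{Introduction}

In this paper we examine how the existence of fixed points of nonexpansive maps depends on the choice of an equivalent norm. All Banach spaces are real. A self-map $T$ of a subset $C$ of a Banach space $(X,\|\cdot\|)$ is {\em nonexpansive} if $\|Tx-Ty\|\le\|x-y\|$ for all $x,y\in C$. The space has the {\em fixed point property} if each nonexpansive self-map of a non-empty closed bounded convex subset of $X$ has a fixed point.

By $|\cdot|$ we denote the supremum norm on $\ell_\infty$ and on its subspace $c_0$. Elements of $\ell_1$ are regarded as functionals on $\ell_\infty$.

Uniformly convex spaces have the fixed point property by the theorem of Browder, G\"ohde and Kirk \cite{Br,Go,Ki}. Dom\'\i nguez Benavides \cite{DB} showed that every reflexive space has it after a renorming, and a recent preprint \cite{OA} asserts that no renorming is needed. The spaces $\ell_1$ and $c_0$ fail the property in their usual norms. By James \cite{Ja}, every renorming of either space contains almost isometric copies of it, and for a long time it was unknown whether the fixed point property implies reflexivity. Lin \cite{Lin} showed that it does not, using a norm from \cite{DJLT}.

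\begin{theorem}[Lin]\label{t:Lin}
The space $\ell_1$ with the norm $\|x\|=\sup_{n}\frac{8^n}{1+8^n}\sum_{i\ge n}|x(i)|$ has the fixed point property.
\end{theorem}

Lin's method was later carried over to other spaces containing $\ell_1$ (see \cite{HJ}). The companion problem (see \cite{DLT01,ACM}) has, as far as we know, remained open.

\begin{problem}\label{pr:main}
Does $c_0$ admit an equivalent norm with the fixed point property?
\end{problem}

Most known results point to a negative answer. In the usual norm, weakly compact convex subsets of $c_0$ have fixed points for nonexpansive maps \cite{Mau}, but no other closed bounded convex subsets do \cite{DLT04}. Every renorming of $c_0$ fails the fixed point property for asymptotically nonexpansive maps \cite{DLT00}. Renormings containing an asymptotically isometric copy of $c_0$ fail it for nonexpansive maps \cite{DLT01}, and so does a wider class of norms found in \cite{ACM}. In the positive direction, the case of affine maps is treated in \cite{NM}.

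Our main result is Theorem~\ref{t:main}, which answers Problem~\ref{pr:main} affirmatively: {\em for every $\e>0$ there is a norm $\|\cdot\|$ on $c_0$ with the fixed point property such that $|x|\le\|x\|\le(1+\e)|x|$.}

The norm resembles a construction of Banakh, Kubi\'s, Novosad, Nowak and Strobin \cite[Proposition 6.2]{BKNNS}. (They trace it to \cite{BI} and note that Miculescu and Mihail found it independently.) Given a topologically contracting function system $\F$, they replace a metric $d$ by
\begin{equation}\label{eq:hat}
\hat d=\sup_n\alpha_nd_n,
\end{equation}
where $d_n(x,y)=\max_{f\in\F^n}d(f(x),f(y))$ and the weights $\alpha_n$ increase strictly to a finite limit. Since $d_n\to0$, the supremum is attained at a finite level, and the growth of the weights makes $\F$ strictly contracting. The earlier norm of Theorem~\ref{t:Lin} has the same shape, with $\F$ consisting of the backward shift.

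Our formula has the shape \eqref{eq:hat} with levels $d_n(x,y)=|x-y|+|\varphi_n(x-y)|$, where $\varphi_n\to0$ in $\ell_1$. The supremum then equals the limit of its terms exactly when $x-y$ satisfies a countable list of linear inequalities, which we are free to prescribe. A first application gives a norm $q$ which detects directions of vectors. A second one gives the norm $\|\cdot\|$, whose list describes the balls of $q$. A $\|\cdot\|$-nonexpansive map without fixed points has to preserve certain distances ``at infinity'' exactly. Hence it respects the list, and in the end it preserves a direction. This leads to a contradiction.

Section~\ref{s:heads} collects elementary facts on limits along ultrafilters, a tool brought into this subject by Maurey \cite{Mau}. The norms are defined in Section~\ref{s:norm}. In Section~\ref{s:self} we construct a self-similar ultrafilter of almost fixed points, imitating Hutchinson's construction of invariant measures \cite{Hut}. Section~\ref{s:main} contains the proof of the main theorem.

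\section{Heads and tails of bounded families}\label{s:heads}

By a {\em family} we mean a bounded map $z:I\to\ell_\infty$ on a set $I$ carrying a fixed ultrafilter, and $\lim$ stands for the limit along this ultrafilter. Let $Q_k$ be the operator replacing the first $k$ coordinates of a vector by zeros, and let $P_kx=x-Q_kx$. The {\em head} $\hd z\in\ell_\infty$ of a family $z$ is its coordinatewise limit. Thus $\lim f(z)=f(\hd z)$ for all $f\in\ell_1$. The {\em tail} of $z$ is the number
$$\tl z=\lim_{k\to\infty}\lim|Q_kz|.$$

A family may depend on several variables $i_1,\dots,i_n$, each with its own ultrafilter. We then write $\lim_{i_1,\dots,i_n}=\lim_{i_1}\cdots\lim_{i_n}$, so the limit in the rightmost variable is taken first. This is again a limit along an ultrafilter. Subscripts at $\hd$ and $\tl$ list the variables in which the limit is taken, the other variables being fixed. Inserting a variable on which a family does not depend changes neither its head nor its tail. Variables ranging over $\IN$ carry a fixed free ultrafilter.

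\begin{lemma}\label{l:ht}
Heads and tails have the following properties:
\begin{enumerate}
\item $\hd$ is linear, and $\tl$ is a seminorm vanishing on constant families in $c_0$;
\item $\lim|z|=\max\{|\hd z|,\tl z\}$;
\item $\dist(\hd z,c_0)=\lim_{k\to\infty}|Q_k\hd z|\le\tl z$;
\item $\tl_{i,j}z=\max\{\tl_i(\hd_jz),\ \lim_i\tl_jz\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement is clear. For (2), let $k\to\infty$ in the equality $\lim|z|=\max\{|P_k\hd z|,\lim|Q_kz|\}$. Applying (2) to $Q_kz$ gives $\lim_j|Q_kz|=\max\{|Q_k\hd_jz|,\tl_jz\}$. Letting $k\to\infty$ yields (3). Taking first the limit in $i$ and then letting $k\to\infty$ yields (4).
\end{proof}

In the next lemma sequences are multiplied coordinatewise.

\begin{lemma}\label{l:cut}
Let $z$ be a family in a convex set $C\subset c_0$. For every $l\in\IN$ there are $c_l\in C$ and $\theta_l\in[0,1]^{\IN}$ such that $\theta_l(i)=1$ for $i\le l$ and $|c_l-\theta_l\hd z|\le1/l$.
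\end{lemma}

\begin{proof}
Choose values $z_k$ of the family with $|P_k(z_k-\hd z)|<1/k$. The bounded sequence $z_k-P_k\hd z$ in $c_0$ tends to zero coordinatewise, hence weakly. By Mazur's theorem some finite convex combination $\sum_{k\ge l}\mu_k(z_k-P_k\hd z)$ has norm at most $1/l$. Put $c_l=\sum_k\mu_kz_k$ and $\theta_l(i)=\sum_{k\ge i}\mu_k$.
\end{proof}

\section{Constructing the norm}\label{s:norm}

Fix $0<\e\le\frac1{100}$ and put
$$\e_n=\e\,2^{-n^3}\quad(n\ge0),\qquad\alpha_n=\frac1{1+\e_n},\qquad M_n=\frac{\e_{n-1}}{\e_n}\quad(n\ge1).$$
The weights $\alpha_n$ increase strictly to $1$. The numbers $M_n$ increase to infinity, and $M_{n-1}/M_n\to0$.

Let $(f_n)_{n\ge1}$ be a sequence in the unit ball of $\ell_1$ which has every point of this ball as a norm cluster point. For $x\in\ell_\infty$ and $s\ge0$ let
$$\Omega(x,s)=\sup_{n\ge1}\alpha_n\big(s+\e_{n-1}|f_n(x)|\big)\qquad\mbox{and}\qquad q(x)=\Omega(x,|x|).$$
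The function $\Omega$ is non-decreasing in $s$, and $\Omega(x,s)\ge s$. Moreover,
\begin{equation}\label{eq:Om}
\Omega(x,s)-s=\sup_{n\ge1}\alpha_n\e_n\big(M_n|f_n(x)|-s\big).
\end{equation}

Let $e_i^*$ be the coordinate functionals, and let $(g_n)_{n\ge1}$ enumerate the functionals $\alpha_k(e_i^*\pm\e_{k-1}f_k)\in\ell_1$, where $i,k\ge1$. Then $q(x)=\sup_n|g_n(x)|$. We use the weights once more and define
$$\|x\|=\sup_{n\ge1}\alpha_n\big(|x|+\e_n|g_n(x)|\big).$$
From now on, diameters and the words ``nonexpansive'' and ``Lipschitz'' refer to $\|\cdot\|$.

\begin{proposition}\label{p:norm}
The functions $q$ and $\|\cdot\|$ are norms on $\ell_\infty$. For every $x\in\ell_\infty$ and every family $z$ we have:
\begin{enumerate}
\item $|x|\le\|x\|\le q(x)\le(1+\e)|x|$;
\item $\lim q(z)=\Omega(\hd z,\lim|z|)$;
\item $\lim\|z\|\le\max\{q(\hd z),\tl z\}$;
\item if $\lim\|z\|\le s\le\lim|z|$, then $q(\hd z)\le s$;
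\item if $z$ takes values in a convex set $C\subset c_0$, then $\tl z=\inf_{c\in C}\lim\|z-c\|$, and $\tl Uz\le\tl z$ for every nonexpansive map $U:C\to C$.
\end{enumerate}
\end{proposition}

\begin{proof}
1. Both functions are suprema of norms. The inequalities follow from $\alpha_n\nearrow1$, $\alpha_n(1+\e_n)=1$ and $\e_{n-1}\le\e$.
\smallskip

2. Let $\varphi_n\to0$ in $\ell_1$. The function $F(x,s)=\sup_n\alpha_n(s+|\varphi_n(x)|)$ is the limit of the functions $\max\{s,\max_{n\le N}\alpha_n(s+|\varphi_n(x)|)\}$, uniformly on bounded sets. Hence $\lim F(z,|z|)=F(\hd z,\lim|z|)$. This proves (2), as well as the formula
\begin{equation}\label{eq:lim}
\lim\|z\|=\sup_n\alpha_n\big(\lim|z|+\e_n|g_n(\hd z)|\big).
\end{equation}

3. By (1) and Lemma~\ref{l:ht}(2), both $\lim|z|$ and $|g_n(\hd z)|$ are at most $\max\{q(\hd z),\tl z\}$. Now apply \eqref{eq:lim}.
\smallskip

4. By \eqref{eq:lim}, $\alpha_n(s+\e_n|g_n(\hd z)|)\le s$ for all $n$, which means that $|g_n(\hd z)|\le s$.
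\smallskip

5. For $c\in C$ we have $\tl z=\tl(z-c)\le\lim\|z-c\|$. Conversely, take the points $c_l$ from Lemma~\ref{l:cut}, and regard $z-c_l$ as a family with the additional leftmost variable $l$. Its head is zero. Since $|\hd z-c_l|\le|Q_l\hd z|+1/l$, Lemma~\ref{l:ht}(2,3) gives $\lim_l\lim|z-c_l|\le\tl z$. By (3), $\lim_l\lim\|z-c_l\|\le\tl z$. Finally, $\tl Uz\le\lim\|Uz-Uc\|\le\lim\|z-c\|$ for all $c\in C$.
\end{proof}

The following lemma explains in what sense $q$ detects directions.

\begin{lemma}\label{l:dir}
Let $h\in\ell_\infty$ and $s>0$.
\begin{enumerate}
\item If $\Omega(h,s)\le s$, then $h=0$.
\item Let $\beta_1,\zeta_1\in(0,1]$, and let $H:[0,\beta_1]\to\ell_\infty$ satisfy
$$\Omega\big(H(\beta)-H(\beta+\zeta),s\big)\le\Omega(\zeta h,s)$$
whenever $0\le\beta\le\beta+\zeta\le\beta_1$ and $\zeta\le\zeta_1$. Then $H(0)-H(\beta_1)=\lambda h$ for some $\lambda\in[-3,3]$.
\end{enumerate}
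\end{lemma}

\begin{proof}
1. By \eqref{eq:Om}, $|f_n(h)|\le s/M_n\to0$. So $f(h)=0$ for every cluster point $f$ of $(f_n)$, and $h=0$.
\smallskip

2. Dividing $H$ and $h$ by $s$, we can assume that $s=1$. For $k\ge2$ let $L_k$ be the least integer with
$$L_k\ge M_{k-1}(1+|h|)+M_k|f_k(h)|,$$
and put $\zeta=\beta_1/L_k$. For large $k$ we have $\zeta\le\zeta_1$. Moreover, $|\zeta h|\le1$, and $M_n|f_n(\zeta h)|\le1$ for all $n\le k$. So in \eqref{eq:Om} with $x=\zeta h$ the terms with $n\le k$ are non-positive, and the other terms are at most $\e_{n-1}\le\e_k$. Thus $\Omega(\zeta h,1)\le1+\e_k$.

By the assumption and \eqref{eq:Om}, each increment $x=H(j\zeta)-H((j+1)\zeta)$, $0\le j<L_k$, satisfies $\alpha_k(M_k|f_k(x)|-1)\le1$. Hence $|f_k(x)|\le3/M_k$. Summing over $j$, we get
$$\big|f_k\big(H(0)-H(\beta_1)\big)\big|\le3L_k/M_k=3|f_k(h)|+o(1)\qquad(k\to\infty).$$
Passing to cluster points of $(f_k)$, we obtain $|f(H(0)-H(\beta_1))|\le3|f(h)|$ for all $f\in\ell_1$, and the claim follows.
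\end{proof}

The next example will not be used later, but it shows the plan of the proof in the simplest situation.

\begin{example}
If $A$ is a nonexpansive linear operator on $(c_0,\|\cdot\|)$ and $\mathrm{id}-A$ is compact, then $A=\mathrm{id}$.
\end{example}

\begin{proof}
Let $(e_n)$ be the unit vectors. The family $A(x+se_n)$ has head $Ax$ and tail $s$. For $s=q(x)$, Proposition~\ref{p:norm}(3,4) gives $q(Ax)\le q(x)$. We apply this inequality to the vectors $x+e_n$ with $|x|\le1$. Proposition~\ref{p:norm}(2) then gives $\Omega(Ax,1)\le\Omega(x,1)$. By Lemma~\ref{l:dir}(2), $Ax\in\IR x$ for all $x$. So $A$ is scalar, and $A=\mathrm{id}$ by compactness.
\end{proof}

Here the exact preservation of tails was used twice. For a nonlinear map on a convex set we first have to find families whose tails are preserved exactly.

\section{Self-similar ultrafilters of almost fixed points}\label{s:self}

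Let $T$ be a nonexpansive self-map of a non-empty closed bounded convex subset of $(c_0,\|\cdot\|)$, and assume that $T$ has no fixed point. This assumption stays in force until it is refuted in the proof of Theorem~\ref{t:main}. A family $z$ in the domain of $T$ is called {\em almost fixed} if $\lim\|Tz-z\|=0$. We start with a standard reduction (cf.\ \cite{Lin}).

\begin{lemma}\label{l:red}
There is a closed convex $T$-invariant set $C$ of positive diameter such that $\tl z\ge\frac13\diam C$ for every almost fixed family $z$ in $C$.
\end{lemma}

\begin{proof}
Let $K$ be a non-empty closed convex invariant set. It is not a singleton. Suppose that $K$ contains an almost fixed family $z$ with $\tl z<\frac13\diam K$. Then the set
$$\{x\in K:\lim\|z-x\|\le\tfrac13\diam K\}$$
is closed, convex and invariant, and its diameter is at most $\frac23\diam K$. It is non-empty by Proposition~\ref{p:norm}(5). So if the lemma failed, we would get a decreasing sequence of non-empty closed invariant sets with diameters tending to zero. Their common point would be fixed.
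\end{proof}

After a translation and a dilation we can assume that $0\in C$ and $\diam C=3$. Then
\begin{equation}\label{eq:big}
\tl z\ge1\mbox{ for every almost fixed family $z$ in $C$.}
\end{equation}

For $a\in\IN$ and $x\in C$ the Banach Contraction Principle gives a unique point $J_ax\in C$ with $J_ax=\frac1ax+(1-\frac1a)TJ_ax$. This equation implies that $J_a:C\to C$ is nonexpansive and
\begin{equation}\label{eq:J}
\|TJ_ax-J_ax\|\le3/a,\qquad\|J_ax-x\|\le a\|Tx-x\|.
\end{equation}
Since $0\in C$, the formula
$$\Phi(a,w,u)=J_a\big(\tfrac25w+\tfrac12u\big)$$
defines a map $\Phi:\IN\times C\times C\to C$.

\begin{proposition}\label{p:self}
There is an ultrafilter $\mathfrak w$ on $C$ such that
\begin{equation}\label{eq:self}
\lim_{a,w,u}\phi\big(\Phi(a,w,u)\big)=\lim_u\phi(u)
\end{equation}
for every Lipschitz function $\phi:C\to\IR$, where $w$ and $u$ run along $\mathfrak w$.
\end{proposition}

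\begin{proof}
For ultrafilters $\mathfrak u,\mathfrak v$ on $C$ let $\varrho(\mathfrak u,\mathfrak v)=\sup_\phi|\lim_{\mathfrak u}\phi-\lim_{\mathfrak v}\phi|$, where $\phi$ ranges over $1$-Lipschitz functions. This is a pseudometric bounded by $3$. Let $\Phi\mathfrak u$ be the image under $\Phi$ of the product ultrafilter on $\IN\times C\times C$, with $\mathfrak u$ on both copies of $C$. The map $\Phi$ is $\frac25$-Lipschitz in $w$ and $\frac12$-Lipschitz in $u$. Changing the ultrafilter in one variable at a time, we get $\varrho(\Phi\mathfrak u,\Phi\mathfrak v)\le\frac9{10}\varrho(\mathfrak u,\mathfrak v)$.

So for any $\mathfrak u$ the sequence $(\Phi^k\mathfrak u)$ is $\varrho$-Cauchy. Let $\mathfrak w$ be one of its cluster points in the compact space of all ultrafilters on $C$. The functions $\mathfrak v\mapsto\lim_{\mathfrak v}\phi$ are continuous on this space. Hence $\varrho(\Phi^k\mathfrak u,\mathfrak w)\to0$, and $\varrho(\Phi\mathfrak w,\mathfrak w)=0$.
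\end{proof}

From now on the variables $u,u',w,w_0,w_1,w_2$ run over $C$ along $\mathfrak w$, and $a,b,l$ run over $\IN$. Let
$$y=\hd_uu\qquad\mbox{and}\qquad\sigma=\tl_uu.$$
By \eqref{eq:J} and \eqref{eq:self}, the family $u$ is almost fixed. Therefore
\begin{equation}\label{eq:u}
1\le\sigma\le3,\qquad q(\tfrac1{10}y)\le\tfrac12\sigma,\qquad\lim_u\|J_au-u\|=0\mbox{ for every }a.
\end{equation}
We shall work with the families
$$m=\Phi(b,w_2,u)\qquad\mbox{and}\qquad v=\Phi(a,w_1,m).$$
We write $\ii$ for the list of variables $w_1,b,w_2,u$, in this order, and put $y_a=\hd_{\ii}v$.

\begin{proposition}\label{p:v}
These families have the following properties:
\begin{enumerate}
\item $\lim_{a,\ii}\phi(v)=\lim_{\ii}\phi(m)=\lim_u\phi(u)$ for every Lipschitz function $\phi:C\to\IR$; in particular, $\hd_{a,\ii}v=\hd_{\ii}m=y$ and $\tl_{a,\ii}v=\tl_{\ii}m=\sigma$;
\item $\lim_{w,u}\|u-w\|=\sigma$;
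\item $|y-y_a|\le\frac12\sigma$ and $\lim_{\ii}\|u-v\|\le\frac34\sigma$ for every $a$;
\item $\tl_uv\le\frac14\sigma$ for all values of the other variables;
\item $\tl_{\ii}v\le\frac9{10}\sigma$ for every $a$, and $\tl_ay_a=\sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
1. For $m$ this is \eqref{eq:self}. Applying \eqref{eq:self} to the function $\phi(\Phi(a,w_1,\cdot))$, we get
\begin{equation}\label{eq:vm}
\lim_{\ii}\phi(v)=\lim_{w,u}\phi\big(\Phi(a,w,u)\big)\quad\mbox{for every }a.
\end{equation}
A second application of \eqref{eq:self} gives the claim for $v$. Heads and tails are determined by the Lipschitz functions $e_i^*$ and $|Q_k(\cdot)|$.
\smallskip

2. Let $\tau(x)=\lim_{u'}\|u'-x\|$ and $r=\lim_w\tau(w)$. Proposition~\ref{p:norm}(5) gives $r\ge\sigma$, and \eqref{eq:u} gives $\tau(J_ax)\le\tau(x)$. By \eqref{eq:self},
$$r=\lim_{a,w,u}\tau\big(\Phi(a,w,u)\big)\le\lim_{w,u,u'}\big\|\tfrac25(u'-w)+\tfrac12(u'-u)+\tfrac1{10}u'\big\|.$$
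The last family has head $\frac1{10}y$ and tail at most $\frac9{10}r+\frac1{10}\sigma$. By Proposition~\ref{p:norm}(3) and \eqref{eq:u}, $r\le\frac9{10}r+\frac1{10}\sigma$. So $r=\sigma$.
\smallskip

3. In the same way, (2), \eqref{eq:u} and Proposition~\ref{p:norm}(3) give, for every $a$,
$$\lim_{w,u}\|u-\Phi(a,w,u)\|\le\lim_{w,u}\big\|\tfrac25(u-w)+\tfrac1{10}u\big\|\le\tfrac12\sigma.$$
By \eqref{eq:vm}, $y_a=\hd_{w,u}\Phi(a,w,u)$, so $|y-y_a|\le\frac12\sigma$. The same estimate shows that $\tl_{\ii}(u-m)\le\frac12\sigma$, and $\hd_{\ii}(u-m)=0$ by (1). Consequently,
$$\lim_{\ii}\|u-v\|\le\lim_{\ii}\big\|\tfrac25(u-w_1)+\tfrac12(u-m)+\tfrac1{10}u\big\|\le\big(\tfrac25+\tfrac14+\tfrac1{10}\big)\sigma=\tfrac34\sigma.$$

4. By Proposition~\ref{p:norm}(5), applied to $J_a$ and $J_b$, we have $\tl_uv\le\frac12\tl_um\le\frac14\sigma$.
\smallskip

5. Likewise, $\tl_{\ii}v\le\frac25\tl_{\ii}w_1+\frac12\tl_{\ii}m=\frac9{10}\sigma$. By (1) and Lemma~\ref{l:ht}(4), $\sigma=\max\{\tl_ay_a,\lim_a\tl_{\ii}v\}$. Hence $\tl_ay_a=\sigma$.
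\end{proof}

\section{The fixed point property of the new norm}\label{s:main}

We keep the notation of Section~\ref{s:self}. The set
$$B=\{x\in C:|x-y|\le(1+\e)\sigma\}$$
is convex. It belongs to $\mathfrak w$ by Proposition~\ref{p:v}(2), because $|w-y|\le\lim_u\|u-w\|$.

In the first two subsections $U:C\to C$ is any nonexpansive map with $\lim_u\|Uu-u\|=0$.

\subsection{Passing from $\|\cdot\|$ to $q$}

Here we use tails in the last variable $u$.

\begin{proposition}\label{p:first}
Fix $a\in\IN$, numbers $\eta,\eta'\in[0,\frac9{10}]$ and points $x,x'\in B$. Then the families $z=(1-\eta)v+\eta x$ and $z'=(1-\eta')v+\eta'x'$ satisfy
$$q\big(\hd_{\ii}(Uz-Uz')\big)\le\max\big\{q\big(\hd_{\ii}(z-z')\big),\ |\eta-\eta'|\sigma\big\}.$$
\end{proposition}

\begin{proof}
Denote the right-hand side by $D$ and put $\rho=\frac14\sigma$. We can assume that $\gamma=\eta'-\eta\ge0$. Then $z-z'=\gamma v+h$, where $h=\eta x-\eta'x'\in c_0$. If $D=0$, then $z=z'$, so let $D>0$. Since $B$ is convex, all families on the segment from $z$ to $z'$ have the same form as $z$. Dividing this segment into $L$ equal parts divides $D$ by $L$. So we can also assume that $D\le\frac15\rho$.

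We insert a new variable $l$ just before $u$. In this proof $\lim$, $\hd$ and $\tl$ without subscripts refer to the list $w_1,b,w_2,l,u$. For a family $F$ put
$$N(F)=\lim_{w_1,b,w_2,l}\tl_uF.$$
Then $N$ is a seminorm, $N(F)\le\lim|F|$, and $N(u)=\sigma$.
\smallskip

{\em Step 1: a lower bound for tails.} By Proposition~\ref{p:v}(3), the family $u-z=(1-\eta)(u-v)+\eta(u-x)$ satisfies
$$\tl(u-z)\le\big(\tfrac34(1-\eta)+\eta\big)\sigma=\sigma-(1-\eta)\rho$$
and
$$q(\hd(u-z))\le(1+\e)^2\big(\tfrac12(1-\eta)+\eta\big)\sigma\le\sigma-(1-\eta)\rho.$$
The last inequality holds because $(1+\e)^2-1\le\frac1{40}\le\frac14(1-\eta)$. Proposition~\ref{p:norm}(3) now gives
$$\lim\|u-Uz\|=\lim\|Uu-Uz\|\le\lim\|u-z\|\le\sigma-(1-\eta)\rho.$$
The same argument applies to $z'$. Since $N(u)=\sigma$, we conclude that
\begin{equation}\label{eq:low}
N(Uz)\ge(1-\eta)\rho\qquad\mbox{and}\qquad N(Uz')\ge(1-\eta')\rho.
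\end{equation}

{\em Step 2: an auxiliary family.} For fixed $w_1,b,w_2$, apply Lemma~\ref{l:cut} to $v$ as a family in $u$. With $\tilde v=\hd_uv$, we obtain $c=c(w_1,b,w_2,l)\in C$ and $\theta\in[0,1]^\IN$ such that $\theta(i)=1$ for $i\le l$ and $|c-\theta\tilde v|\le1/l$. Put
$$s=\frac{D-\gamma\rho}{2D}\in[0,1],\qquad d=\frac{D^2-\gamma^2\rho^2}{2D\rho}\in[0,\tfrac1{10}],\qquad\nu=1-\eta'+s\gamma-d\ge0,$$
and
$$p=z'+s(z-z')-d(v-c)=\nu v+dc+s\eta x+(1-s)\eta'x'.$$
The last expression is a convex combination, so $p$ takes values in $C$. Since $c$ does not depend on $u$, Propositions~\ref{p:norm}(5) and \ref{p:v}(4) give $N(Up)\le N(p)\le\nu\rho$.

Let $(Z,\xi)$ be either of the pairs $(z,1-s)$ and $(z',-s)$. By the choice of $s$ and $d$,
\begin{equation}\label{eq:xi}
Z-p=\xi(\gamma v+h)+d(v-c)\qquad\mbox{and}\qquad(\xi\gamma+d)\rho=|\xi|D.
\end{equation}
The coefficient of $v$ in $Z$ is $\nu+\xi\gamma+d$. Hence \eqref{eq:low} yields
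\begin{equation}\label{eq:ge}
\lim|UZ-Up|\ge N(UZ)-N(Up)\ge|\xi|D.
\end{equation}

{\em Step 3: the opposite estimate.} We claim that
\begin{equation}\label{eq:le}
\lim\|Z-p\|\le|\xi|D.
\end{equation}
Fix $w_1,b,w_2$. By \eqref{eq:xi} and Proposition~\ref{p:v}(4), $\tl_u(Z-p)\le|\xi|D$. Up to an error of at most $1/l$, the vector $\hd_u(Z-p)$ equals
$$\xi(\gamma\tilde v+h)+d(1-\theta)\tilde v.$$
The first $l$ coordinates of this vector are bounded in absolute value by $|\xi|\,|\gamma\tilde v+h|$. The other coordinates are bounded by
$$\max\{|\xi\gamma|,|\xi\gamma+d|\}\,|Q_l\tilde v|+|Q_lh|.$$
As $l\to\infty$, the last expression has a limit not exceeding $|\xi|D$. Indeed, $h\in c_0$, $\gamma\rho\le D$, and $\lim_l|Q_l\tilde v|\le\rho$ by Lemma~\ref{l:ht}(3). So Lemma~\ref{l:ht}(2) gives
$$\lim_{l,u}|Z-p|\le|\xi|\max\big\{\lim_u|\gamma v+h|,\ D\big\}.$$
Now take the limit in $w_1,b,w_2$. By Lemma~\ref{l:ht}(2) and Proposition~\ref{p:v}(5),
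$$\lim|\gamma v+h|=\max\{|\hd(z-z')|,\ \gamma\tl v\}\le D.$$
Thus $\tl(Z-p)\le\lim|Z-p|\le|\xi|D$. Since $\hd(v-c)=0$, we also have $q(\hd(Z-p))=|\xi|\,q(\hd(z-z'))\le|\xi|D$. Now \eqref{eq:le} follows from Proposition~\ref{p:norm}(3).
\smallskip

{\em Step 4: conclusion.} Since $U$ is nonexpansive, \eqref{eq:ge} and \eqref{eq:le} give
$$\lim\|UZ-Up\|\le|\xi|D\le\lim|UZ-Up|.$$
By Proposition~\ref{p:norm}(4), $q(\hd(UZ-Up))\le|\xi|D$. Adding these inequalities for the two pairs $(Z,\xi)$, we obtain $q(\hd(Uz-Uz'))\le(1-s)D+sD=D$.
\end{proof}

\subsection{Passing from $q$ to directions}

Next we use tails in the variable $a$. Fix a point $x_0\in B$ and add a leftmost variable $w_0$, which runs over $B$ along $\mathfrak w$. In this subsection $\lim$, $\hd$ and $\tl$ without subscripts refer to the list $w_0,a,\ii$. For $(\eta,\beta)$ in the triangle
$$\Delta=\{(\eta,\beta):0\le\eta\le\tfrac9{10},\ 0\le\beta\le\tfrac9{10}\eta\}$$
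consider the family
$$z_{\eta,\beta}=(1-\eta)v+(\eta-\beta)w_0+\beta x_0.$$
For fixed $w_0$ and $a$ it has the form required in Proposition~\ref{p:first}.

\begin{proposition}\label{p:second}
There is $\lambda\in[-3,3]$ such that $\hd Uz_{\frac8{10},\frac7{10}}=y-\lambda(y-x_0)$.
\end{proposition}

\begin{proof}
Put $G_{\eta,\beta}=\hd_{\ii}Uz_{\eta,\beta}$, which is a family in the variables $w_0,a$. Its head is $H(\eta,\beta)=\hd Uz_{\eta,\beta}$.
\smallskip

{\em Step 1: differences.} For $0\le\zeta\le\frac9{10}\gamma$ let
$$E_{\gamma,\zeta}=(\gamma-\zeta)(v-w_0)+\zeta(v-x_0).$$
By Proposition~\ref{p:v}(1,2), the family $v-w_0$ has head $0$ and tail at most $\sigma$, while $v-x_0$ has head $y-x_0$ and tail $\sigma$. Also, $q(\zeta(y-x_0))\le\frac9{10}(1+\e)^2\gamma\sigma\le\gamma\sigma$. So Proposition~\ref{p:norm}(3) gives
\begin{equation}\label{eq:E}
\hd E_{\gamma,\zeta}=\zeta(y-x_0)\qquad\mbox{and}\qquad\lim\|E_{\gamma,\zeta}\|\le\gamma\sigma.
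\end{equation}

{\em Step 2: tails are preserved.} For a family $F$ in the variables $w_0,a$ put $N'(F)=\lim_{w_0}\tl_aF$. This is a seminorm with $N'(F)\le\lim|F|$. We claim that
\begin{equation}\label{eq:N}
N'(G_{\eta,\beta})=(1-\eta)\sigma\qquad\mbox{for all }(\eta,\beta)\in\Delta.
\end{equation}
For every $w_0$, Lemma~\ref{l:ht}(4) and Proposition~\ref{p:norm}(5) give
$$\tl_aG_{\eta,\beta}\le\tl_{a,\ii}Uz_{\eta,\beta}\le\tl_{a,\ii}z_{\eta,\beta}=(1-\eta)\sigma.$$
On the other hand, $\lim\|Uv-v\|=0$ by Proposition~\ref{p:v}(1), and $v-z_{\eta,\beta}=E_{\eta,\beta}$. By \eqref{eq:E},
$$\lim|y_a-G_{\eta,\beta}|\le\lim\|v-Uz_{\eta,\beta}\|\le\lim\|v-z_{\eta,\beta}\|\le\eta\sigma.$$
Since $N'(y_a)=\sigma$ by Proposition~\ref{p:v}(5), this proves \eqref{eq:N}.
\smallskip

{\em Step 3: comparison of heads.} Let $(\eta,\beta)$ and $(\eta',\beta')=(\eta+\gamma,\beta+\zeta)$ belong to $\Delta$, where $0\le\zeta\le\frac9{10}\gamma$. Then $z_{\eta,\beta}-z_{\eta',\beta'}=E_{\gamma,\zeta}$. By Proposition~\ref{p:first},
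$$q(G_{\eta,\beta}-G_{\eta',\beta'})\le\max\{q(\hd_{\ii}E_{\gamma,\zeta}),\ \gamma\sigma\}\qquad\mbox{for all }w_0,a.$$
We take the limit in $w_0,a$, using Proposition~\ref{p:norm}(2) on both sides. By \eqref{eq:N}, $\lim|G_{\eta,\beta}-G_{\eta',\beta'}|\ge\gamma\sigma$. By \eqref{eq:E}, $\lim|\hd_{\ii}E_{\gamma,\zeta}|\le\gamma\sigma$. Since $\Omega(x,s)$ is non-decreasing in $s$ and is at least $s$, we get
\begin{equation}\label{eq:key}
\Omega\big(H(\eta,\beta)-H(\eta',\beta'),\gamma\sigma\big)\le\Omega\big(\zeta(y-x_0),\gamma\sigma\big).
\end{equation}

{\em Step 4: conclusion.} For $\zeta=0$ the right-hand side of \eqref{eq:key} equals $\gamma\sigma$. So by Lemma~\ref{l:dir}(1), $H(\eta,\beta)$ does not depend on $\eta$, and we denote it by $H(\beta)$. In particular, $H(0)=H(0,0)=\hd Uv=y$.

Now use \eqref{eq:key} with $\eta=\frac8{10}$ and $\eta'=\frac9{10}$. It shows that $H$ satisfies the assumption of Lemma~\ref{l:dir}(2) with $h=y-x_0$, $s=\frac1{10}\sigma$, $\beta_1=\frac7{10}$ and $\zeta_1=\frac9{100}$. Hence $y-H(\frac7{10})=\lambda(y-x_0)$ for some $\lambda\in[-3,3]$.
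\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{t:main}
For every $\e>0$ there is a norm $\|\cdot\|$ on $c_0$ such that $|x|\le\|x\|\le(1+\e)|x|$ for all $x\in c_0$ and the space $(c_0,\|\cdot\|)$ has the fixed point property.
\end{theorem}

\begin{proof}
We can assume that $\e\le\frac1{100}$, and we take the norm from Section~\ref{s:norm}. Suppose that it fails the fixed point property, so that the preceding constructions apply. Let
$$z=z_{\frac8{10},\frac7{10}}=\tfrac2{10}v+\tfrac1{10}w_0+\tfrac7{10}x_0.$$
Then $\tl_{w_0,a,\ii}z\le\frac3{10}\sigma\le\frac9{10}$. For $n\in\IN$ put $h_n=\hd_{w_0,a,\ii}J_nz$. By Proposition~\ref{p:norm}(5) and Lemma~\ref{l:ht}(3),
$$\dist(h_n,c_0)\le\tl_{w_0,a,\ii}J_nz\le\tfrac9{10}.$$

By \eqref{eq:u}, Proposition~\ref{p:second} applies to $U=J_n$. So all the vectors $h_n$ lie on the compact segment $\{y-\lambda(y-x_0):|\lambda|\le3\}$. Along the ultrafilter on $\IN$ they converge in norm to some $h_\infty$. Therefore
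$$\tl_nh_n=\dist(h_\infty,c_0)=\lim_n\dist(h_n,c_0)\le\tfrac9{10}.$$
By Lemma~\ref{l:ht}(4), the family $J_nz$ in the variables $n,w_0,a,\ii$ has tail at most $\frac9{10}$. But it is almost fixed by \eqref{eq:J}, which contradicts \eqref{eq:big}.
\end{proof}

The fixed point property passes to closed subspaces, so we obtain:

\begin{corollary}
Every Banach space isomorphic to a subspace of $c_0$ admits an equivalent norm with the fixed point property.
\end{corollary}

Taking into account the standard isomorphic properties of $c_0$, we also get:

\begin{corollary}
There is a non-reflexive Banach space with the fixed point property which has a separable dual, and hence contains no isomorphic copy of $\ell_1$. The fixed point property implies neither weak sequential completeness nor the Radon--Nikod\'ym property.
\end{corollary}

Theorem~\ref{t:main} does not extend to $\ell_\infty$ or to $c_0(\Gamma)$ with uncountable $\Gamma$, since these spaces fail the fixed point property in every equivalent norm (see \cite{DLT01}). Our proof relies on the maximum formula of Lemma~\ref{l:ht}(2), and we do not know what can replace it in general separable spaces.

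\begin{problem}
Does every separable Banach space admit an equivalent norm with the fixed point property? Is this true at least for the spaces $C(K)$ with $K$ countable and compact?
\end{problem}

\end{document}
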